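# Invariant circles and ergodicity for piecewise linear area-preserving maps of the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which irrational rotation numbers force a homogeneous piecewise linear area-preserving homeomorphism of the plane to have invariant circles. The same condition is optimal for the $C^1$ linearization of circle diffeomorphisms whose second derivative has bounded variation. We also show that the recurrence $x_{n+1}=\mu|x_n|-x_{n-1}$ is ergodic on the whole plane for uncountably many $\mu$, which proves a conjecture of Herman. Finally, we prove the density conjecture of Beardon, Bullett and Rippon, and Conjectures A and B of Lagarias and Rains.

## 1. Introduction

Let $\mathcal F$ be the group of homeomorphisms of $\mathbb R^2$ that agree with an element of $SL(2,\mathbb R)$ on each of finitely many sectors at the origin. It contains Herman's Froeschlé group [H3], and in particular the maps

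$$T_{ab}(x,y)=\begin{cases}(ax-y,\,x),&x\ge0,\\(bx-y,\,x),&x<0.\end{cases}$$

With $a=\nu+\mu$ and $b=\nu-\mu$, the orbits of $T_{ab}$ are the solutions of $x_{n+1}=\mu|x_n|+\nu x_n-x_{n-1}$.

Each $T\in\mathcal F$ acts on the circle of rays, so it has a rotation number. Let $\Omega_P\subset\Omega_R\subset\Omega_{SB}$ be the sets of $(a,b)$ for which $T_{ab}$, respectively, has finite order, is conjugate to a rotation, or has a nonzero bounded orbit.

### Previous results

Herman [H3] proved that a map in the Froeschlé group with irrational rotation number either is conjugate to a rotation or has a dense orbit. He proved that the first case holds when the rotation number has bounded partial quotients.

Lagarias and Rains [LR2] found piecewise conic invariant circles for $T_{ab}$ when the rotation number is irrational and $(0,1)$ and $(0,-1)$ lie on one orbit. These parameters lie on countably many curves. In [LR3] they showed that $\Omega_{SB}$ is closed, and that its slice at a fixed transcendental $\mu$ is a Cantor set. See [RSV] for a later account. These works leave the following problems open.

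- Herman conjectured that some element of the Froeschlé group has a dense orbit ([H3, p. 221]; see [LR1, §1]). Beardon, Bullett and Rippon [BBR] suggested that this might happen for $T_{ab}$, even with $\nu=0$.
- They also conjectured that $\Omega_P$ is dense in $\Omega_R$. Conjecture A of [LR2] says that the periodic and piecewise conic parameters together are dense in $\Omega_{SB}$.
- Conjecture B of [LR3] says that $\Omega_{SB}$ has positive area and that every slice has positive length. That paper also asks whether the slice is a Cantor set for every $\mu\ne0$.

For $C^3$ circle diffeomorphisms, irrationality exponent below $3$ implies $C^1$ linearizability [KO, KT]. Those theorems do not apply here, because the second derivative of our circle maps jumps. Sharp regularity conditions for bounded partial quotients are given in [LW]. Exact arithmetic conditions are known for analytic diffeomorphisms: the Brjuno condition locally, and Yoccoz's condition $\mathcal H$ globally [Y2].

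### New results

For irrational $\alpha$ with convergents $p_n/q_n$, put
$$\alpha_n=|q_n\alpha-p_n|,\qquad \rho_n=\alpha_{n+1}/\alpha_n .$$

**Definition.** We write $\alpha\in\mathcal B$ if $\sum q_{n+1}/q_n^2<\infty$. We write $\alpha\in\mathcal A$ if, for every $m\ge1$, the solution of
$$x_m=\tfrac1{10},\qquad x_{n+1}=x_n(\rho_n+x_n)\tag{1}$$
satisfies $x_n=O(\alpha_n)$.

By Lemma 5, $\mathcal A\subsetneq\mathcal B$, and $\mathcal A$ contains every number of irrationality exponent below $3$. In particular it has full measure.

Let $\mathcal D$ be the class of orientation-preserving $C^1$ diffeomorphisms $f$ of $\mathbb T=\mathbb R/\mathbb Z$ with $f'$ Lipschitz and $f''$ of bounded variation. *Linearizable* means $C^1$-conjugate to a rotation.

**Theorem 1.** *For irrational $\alpha$ the following are equivalent.*

1. *$\alpha\in\mathcal A$.*
2. *Every $T\in\mathcal F$ with rotation number $\alpha$ has an invariant circle.*
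3. *Every $f\in\mathcal D$ with rotation number $\alpha$ is linearizable.*

*Statement 3 holds for all $f$ with $\operatorname{Var}f''$ sufficiently small if and only if $\alpha\in\mathcal B$.*

The counterexamples in Theorem 1 need not have the form $T_{ab}$. The next result shows that the exponent $3$ is sharp within that family too. Write $\|\cdot\|$ for the distance to $\mathbb Z$.

**Theorem 2.** *Let $a\ne b$, let $T_{ab}$ have irrational rotation number $\alpha$, and let $\beta$ be the frequency of positive terms in a nonzero solution. If $T_{ab}$ has an invariant circle, then*
$$\sum_n\frac{q_{n+1}}{q_n^2}\,\|q_n\beta\|<\infty.\tag{2}$$
*For each irrational $\alpha\in(0,\frac13)\setminus\mathcal B$, uncountably many $T_{ab}$ with rotation number $\alpha$ have a dense orbit.*

**Theorem 3.** *Let $\mathcal L$ be a parameter line $\{\mu=\mu_0\}$ with $\mu_0\ne0$, or the half-line $\{\nu=0,\ \mu>0\}$. Let $\Sigma\subset\mathcal L$ be the nonempty closed set where the rotation number is not locally constant along $\mathcal L$.*

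*(a) $\Sigma$ is perfect and nowhere dense in $\mathcal L$.*

*(b) Every nonempty relatively open subset of $\Sigma$ has positive length.*

*(c) $\Sigma\setminus\Omega_R$ has Hausdorff dimension at most $2/3$.*

*(d) For a residual set of parameters in $\Sigma$, the map $T_{ab}$ is ergodic for Lebesgue measure on $\mathbb R^2$. In particular almost every orbit is dense.*

On every line $\mu=\mu_0$ one has $\Sigma=\mathcal L\cap\Omega_{SB}$ [LR3, Theorems 2.1 and 3.2], and for $\mu_0=0$ this is an interval. So (a) answers the Cantor set question and (b) proves Conjecture B. By (c), almost every parameter in $\Omega_{SB}$ has invariant circles. Part (d) proves Herman's conjecture and confirms the suggestion of [BBR].

**Theorem 4.** *The closure of $\Omega_P$ is $\Omega_{SB}$.*

This proves both density conjectures.

The main tool is Proposition 7, which computes one step of renormalization. The strength of the singularities obeys (1) as an upper bound, up to constants. It obeys (1) as a lower bound when two singularities are suitably placed.

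## 2. Preliminaries

### Arithmetic

We use the standard facts
$$\rho_n<1,\qquad \rho_n\rho_{n+1}<\tfrac12,\qquad \max(\tfrac12,1-\rho_n)\le q_{n+1}\alpha_n\le1 .$$
They give $\alpha_n/\rho_n\asymp q_{n+2}/q_{n+1}^2$.

Suppose $0\le x_m\le\frac1{10}$ and $0\le x_{n+1}\le x_n(\rho_n+x_n)$. Then $x_{m+1}\le1.1x_m$ and $x_{m+2}\le\frac34x_m$, so
$$x_n\le2\,(0.9)^{n-m}x_m.\tag{3}$$

In (1), the ratio $x_n/\alpha_n$ is multiplied by $1+x_n/\rho_n$ at each step. Hence $\alpha\in\mathcal A$ if and only if $\sum x_n/\rho_n<\infty$ for every $m$.

**Lemma 5.** *$\mathcal A\subsetneq\mathcal B$, and $\mathcal A$ contains all numbers of irrationality exponent below $3$.*

*Proof.* Since $x_n/\alpha_n$ increases, $\mathcal A\subset\mathcal B$. Since $x_{n+1}\ge x_n^2$ and $m$ is arbitrary, $\alpha\in\mathcal A$ forces $2^{-n}\log q_n\to0$. The partial quotients $a_{n+1}=\lceil q_n/n^2\rceil$, with $q_1$ large, define an element of $\mathcal B$ for which this fails.

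Now let the exponent be below $3$, and put $A_n=-\log\alpha_n$. There are $0<\gamma<\gamma'<1$ with $A_{n+1}\le(1+\gamma)A_n$ for large $n$. Call $n$ *good* if $\rho_n\ge x_n^{\gamma'}$, and *bad* otherwise. For good $n$ we have $x_n/\rho_n\le x_n^{1-\gamma'}$, which is summable by (3). It remains to show that only finitely many $n$ are bad.

Put
$$Z_n=-\log x_n+\sum_{j=m}^{n-1}x_j^{1-\gamma'}-C,$$
with $C$ so large that $Z_n\le A_n$ for all $n$. Then $Z_n\to\infty$. At a good step $Z_{n+1}-Z_n\ge A_{n+1}-A_n$, so $Z_n/A_n$ does not decrease. At a bad step $x_{n+1}\le2x_n^{1+\gamma'}$, so $Z_n/A_n$ is multiplied by at least $(1+\gamma'-o(1))/(1+\gamma)$. As $Z_n/A_n\le1$, this happens only finitely often. ∎

### From the plane to the circle

Let $\gamma:\mathbb T\to\mathbb R^2$ parametrize either the unit circle or the square $|x|+|y|=1$, with $\det(\gamma,\gamma')$ a positive constant. Area preservation gives
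$$T\gamma(x)=f'(x)^{-1/2}\gamma(f(x)),\tag{4}$$
where $f\in\mathcal D$ is the action of $T\in\mathcal F$ on rays. For the square, (4) is a bijection between $\mathcal F$ and the piecewise Möbius elements of $\mathcal D$. Indeed, if $\gamma$ is affine and $f$ is Möbius, then the right side of (4) is affine in $x$.

In the coordinates $(x,s)\mapsto e^{-s/2}\gamma(x)$, the map $T$ is the skew product
$$(x,s)\mapsto(f(x),\,s+\log f'(x)).\tag{5}$$
For irrational rotation number, the theorems of Denjoy and of Gottschalk and Hedlund [GH, Ch. 14] give Herman's dichotomy:

- If $\log f'$ is a continuous coboundary, then $f$ is linearizable and $T$ is conjugate to a rotation.
- Otherwise $f$ is not linearizable, and $T$ has a dense orbit and no invariant circle.

In particular, 3 implies 2 in Theorem 1.

Fix $\Lambda\in\{0,8\pi^2\}$. For $f\in\mathcal D$ put $Nf=f''/f'$, and define a finite signed measure $\sigma_f$ by
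$$d(Nf)=\big(\tfrac12(Nf)^2+\Lambda(1-f'^2)\big)\,dx+\sigma_f.\tag{6}$$
This is a Schwarzian derivative. The chain rule gives
$$\sigma_{f^j}(E)=\sum_{i=0}^{j-1}\int_{f^iE}Df^i(f^{-i}z)\,d\sigma_f(z).\tag{7}$$

Take $\Lambda=0$ for the square and $\Lambda=8\pi^2$ for the circle. Then for maps coming from $\mathcal F$, the measure $\sigma_f$ consists only of the jumps of $Nf$.

Call $f$ a *two-break map* if $\sigma_f$ consists of exactly two nonzero atoms. For $T_{ab}$ we always use the unit circle. If $a\ne b$, this gives a two-break map with breaks at the rays $c_\pm$ through $(0,\pm1)$.

### Denjoy estimates

Let $f\in\mathcal D$ have irrational rotation number $\alpha$ and invariant probability measure $\omega$. We identify $f$ with a lift. For $n\ge1$ put
$$g_n=f^{q_n}-p_n,\quad m_n=|g_n-\mathrm{id}|,\quad M_n=\max m_n,\quad w_n=\frac{m_{n+1}}{m_n},\quad W_n=\max w_n .$$
A *cell* of level $n$ is an interval with endpoints $x$ and $g_n(x)$. Let $J_n(x)$ be the interval with endpoints $g_n^{\pm2}(x)$.

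Unless stated otherwise, constants depend only on an upper bound for $V=\operatorname{Var}\log f'$. The following facts are classical [H2, Y1].

**(D1)** $|\log g_n'|\le V$ and $\int m_n\,d\omega=\alpha_n$. Also $m_{n+1}\le Cm_n$ and $m_{n+2}\le(1+e^{-V})^{-1}m_n$.

**(D2)** Consecutive points of $\{f^{-j}x:0\le j<q_{n+1}\}$ are at $\omega$-distance $\alpha_n$ or $\alpha_n+\alpha_{n+1}$. The intervals $f^jJ_n(x)$, $0\le j<q_{n+1}$, cover $\mathbb T$ with multiplicity at most $5$.

**(D3)** For $y\in J_n(x)$ and $0\le j\le2q_{n+1}$, we have $m_n(y)\asymp m_n(x)$ and $Df^j(y)\asymp m_n(f^jx)/m_n(x)$.

By (D1), $w_n$ takes the value $\rho_n$. Define
$$\kappa_n=\int m_n\,d|\sigma_f|,\qquad\eta_n=\kappa_n^{1/2}+\Lambda M_n .$$
By (D1) there is $\theta=\theta(V)<1$ with $\eta_{n+j}\le C\theta^j\eta_n$. By (7), (D2) and (D3),
$$|\sigma_{f^j}|(J_n(x))\le C\kappa_n/m_n(x)\qquad(0\le j\le2q_{n+1}).\tag{8}$$

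## 3. One step of renormalization

Throughout this section $\eta=\eta_n$ is below a small constant depending only on $V$. We write $\kappa,\rho,W$ for $\kappa_n,\rho_n,W_n$. The first lemma adapts an argument of Yoccoz [Y1].

**Lemma 6.** *For $0\le j\le q_{n+1}$ we have $|Nf^j|\le C\eta/m_n$. Moreover $|g_n'-1|+|g_{n+1}'-1|\le C\eta$.*

*Proof.* Let $m_*=m_n(z_*)$ be the minimum of $m_n$, and let $N=Nf^j$ with $j\le2q_{n+1}$. By (6), (8) and (D3), the measure $dN-\frac12N^2dx$ has total variation at most $B=C\eta^2/m_*$ on any interval of length $m_*$.

Let $A=\max|N|$, counting one-sided limits as values, and suppose $A>B$. If $N(x_0)=A$, then $N\ge A-B$ on $[x_0,x_0+m_*]$. Integrating over this interval gives
$$A\ge A-B+\tfrac12m_*(A-B)^2 .$$
If $N(x_0)=-A$, integrate to the left instead. In every case $A\le C\eta/m_*$.

Any $x\in\mathbb T$ equals $f^iz$ with $z\in J_n(z_*)$ and $0\le i<q_{n+1}$. The first claim follows from (D3) and the identity
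$$Nf^j(x)\,Df^i(z)=Nf^{i+j}(z)-Nf^i(z).$$

Next choose $z_0$ with $g_n'(z_0)=1$, and write $x=f^iz$ with $z\in J_n(z_0)$. Then
$$\log g_n'(x)=\big[\log g_n'(z)-\log g_n'(z_0)\big]+\big[\log Df^i(g_nz)-\log Df^i(z)\big].$$
Both brackets are $O(\eta)$ by the first claim. The same argument applies at level $n+1$, since $\eta_{n+1}\le C\eta$. ∎

Put $g=g_{n+1}$ and let $0\le j\le q_{n+1}$. By Lemma 6, $m_n$ and $Df^j$ vary on $J_n(x)$ by a factor $1+O(\eta)$. Since $f^j$ commutes with $g_n$ and $g$, the same lemma gives
$$w_n(f^jx)=w_n(x)(1+O(\eta)),\qquad g'(f^jx)=g'(x)+O(\eta W).\tag{9}$$
Every point can be moved into a given cell by boundedly many such maps or their inverses. **So every cell contains all values of $w_n$ and $g'$, up to the errors in (9).**

For a cell $K=[x_0,x_0+\ell]$ define
$$u(t)=m_{n+1}(x_0+\ell t)/\ell=w_n(x_0+\ell t)(1+O(\eta)),\qquad0\le t\le1 .$$
For $0\le d\le1$ define
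$$\phi_d(t)=\begin{cases}\frac12(1-d)\,t\,(d-t),&0\le t\le d,\\-\frac12d\,(t-d)(1-t),&d\le t\le1.\end{cases}$$
This function is $C^1$, vanishes at $0$, $d$ and $1$, and has $\phi_d'(0)=\phi_d'(1)$. Its second derivative jumps by $1$ at $d$. Also
$$\operatorname{osc}\phi_d=\frac{d(1-d)}8,\qquad\int_0^1|\phi_d''|=2d(1-d),\qquad\int_0^1\phi_d=-\frac{d(1-d)(1-2d)}{12}.\tag{10}$$

**Proposition 7.** *(a) Everywhere, $w_n=\rho(1+O(\eta))+O(\kappa)$.*

*(b) Let $f$ be a two-break map with breaks $c,c'$, and let $K$ be the cell with left endpoint $c$. Its interior contains at most one point $f^{-j}c'$ with $0\le j<q_{n+1}$. Write this point as $c+\ell d$, and put $d=0$ if there is none. Let $k=(-1)^{n+1}\sigma_f(\{c'\})\,m_n(c')$. Then*
$$u=u(0)+k\phi_d+O(\eta W).\tag{11}$$
*Moreover $|g'-1|\le CW$ on all of $\mathbb T$.*

*Proof.* The endpoints of a cell are related by $g_n$, so (9) gives
$$\int_0^1u'=O(\eta W),\qquad\int_0^1u''=O(\eta W).\tag{12}$$
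Let $\epsilon=(-1)^{n+1}$, the sign of $g-\mathrm{id}$. Then $u'=\epsilon(g'-1)$ and $u''=\epsilon\ell g''$. By (6),
$$du''=R\,dt+\epsilon\ell g'\sigma_g,\qquad R=\tfrac32\ell\,(Ng)\,u''+\epsilon\Lambda\ell^2g'(1-g'^2).$$
Lemma 6 gives $|R|\le C\eta(|u'|+|u''|)$. By (8), the measure $\ell g'\sigma_g$ has mass $O(\kappa)$ on $K$.

(a) Together with (12), these bounds give
$$\|u'\|_\infty+\|u''\|_\infty\le C(\eta W+\kappa)+C\eta(\|u'\|_\infty+\|u''\|_\infty).$$
Absorb the last term and use (9). We get $\operatorname{osc}w_n\le C(\eta W+\kappa)$. Since $w_n$ takes the value $\rho$, it follows that $W\le C(\rho+\kappa)$, and (a) follows.

(b) By (D2) and (7), the restriction of $\epsilon\ell g'\sigma_g$ to the interior of $K$ is zero if $d=0$. Otherwise it is a single atom at $d$, of size $k^*=k(1+O(\eta))$. Put $k^*=k$ if $d=0$.

The function $v=u-k^*\phi_d$ satisfies (12), and $dv''=R\,dt$. By (10),
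$$\int_0^1|R|\le C\eta\big(\|v'\|_\infty+\|v''\|_\infty+|k|d(1-d)\big).$$
Arguing as in (a), we get $\|v'\|_\infty\le C\eta(W+|k|d(1-d))$. Since $\operatorname{osc}u\le CW$, formula (10) now gives $|k|d(1-d)\le CW$. This proves (11), and also $|u'|\le CW$. The bound on $g'-1$ extends to $\mathbb T$ by (9). ∎

We also need to locate the point in (b). Put $\beta=\omega([c,c'])$. Let $y$ be the first point of $\{f^{-j}c':0\le j<q_{n+1}\}$ at or to the right of $c$, and put $\vartheta=q_{n+1}\,\omega([c,y])$. Since $\omega([c,y])\equiv\beta-j\alpha\pmod 1$, (D2) gives
$$0\le\vartheta\le1+\rho,\qquad\|\vartheta-q_{n+1}\beta\|\le\rho,\qquad1-\rho\le q_{n+1}\,\omega(K)\le1.\tag{13}$$

## 4. Linearization and its obstruction

**Lemma 8.** *A map $f\in\mathcal D$ with irrational rotation number is linearizable if and only if $\sum\operatorname{osc}\log w_n<\infty$.*

*Proof.* Put $\psi_n=\log(w_n/\rho_n)$. Each $\psi_n$ vanishes somewhere. So if the series converges, $m_n/\alpha_n$ converges uniformly to a positive continuous function $m$. Since $(m_n\circ f)/m_n\to f'$, we have $m\circ f=f'm$. Thus $f$ is linearizable.

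Conversely, let $f$ be linearizable. Then the partial sums of $\sum\psi_n$ are uniformly bounded. For large $n$, use (9) to choose inductively a point $z_{n+1}$, in a level $n$ cell with endpoint $z_n$, such that
$$\psi_n(z_{n+1})\ge\max\psi_n-C\eta_n.$$
The limit $z$ of these points is within $\omega$-distance $4\alpha_{n+1}$ of $z_{n+1}$. Lemma 6 at levels $n$ and $n+1$ gives $\psi_n(z)\ge\max\psi_n-C\eta_n$. Hence $\sum\max\psi_n<\infty$. The minima are treated in the same way. ∎

### Sufficiency in Theorem 1

Take $\Lambda=0$. For large $n$, Proposition 7(a) gives
$$\kappa_{n+1}\le W_n\kappa_n\le\kappa_n(\rho_n+C\kappa_n)(1+C\eta_n).$$
So $y_n=C\kappa_n\prod_{j\ge n}(1+C\eta_j)$ tends to $0$ and satisfies $y_{n+1}\le y_n(\rho_n+y_n)$.

If $\alpha\in\mathcal A$, comparison with (1) for large $m$ gives $\sum\kappa_n/\rho_n<\infty$. By Proposition 7(a) and Lemma 8, $f$ is linearizable. Thus 1 implies 3.

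Now let $\alpha\in\mathcal B$ and let $\operatorname{Var}f''$ be small. Then $V$ and $|\sigma_f|(\mathbb T)$ are small, so the inequality for $y_n$ holds for all $n\ge1$, and $y_1$ is small. Unless all $y_n$ vanish,
$$\frac{\alpha_{n+1}}{y_{n+1}}\ge\frac{\alpha_n}{y_n}-\frac{\alpha_n}{\rho_n}.$$
As $\sum\alpha_n/\rho_n<\infty$, we get $y_n=O(\alpha_n)$ once $y_1$ is small enough. Again $\sum\kappa_n/\rho_n<\infty$, and $f$ is linearizable. ∎

### The obstruction

**Proposition 9.** *A linearizable two-break map with irrational rotation number satisfies (2), where $\beta=\omega([c,c'])$.*

*Proof.* Here constants may depend on $f$. The measure $\omega$ has a positive continuous density, so $m_n\asymp\alpha_n$ and $W_n\asymp\rho_n$. Let $d_n$ be the number $d$ of Proposition 7(b). By (10) and (11),
$$\frac{\alpha_n}{\rho_n}\,d_n(1-d_n)\le C(\operatorname{osc}\log w_n+\eta_n).$$
The right side is summable by Lemma 8.

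By (13), $\|q_{n+1}\beta\|\le C(d_n(1-d_n)+\rho_n)$. This includes the case $d_n=0$, where $\vartheta$ is within $\rho_n$ of $0$ or $1$. Therefore $\sum(\alpha_n/\rho_n)\|q_{n+1}\beta\|<\infty$, which is (2). ∎

If $\alpha\notin\mathcal B$, then **(2) fails for almost every $\beta$**. Otherwise the series would be bounded on a set $E$ of positive measure, although $\int_E\|q_n\beta\|\,d\beta\to|E|/4$.

**Proof of Theorem 2.** The first statement is Proposition 9.

Fix an irrational $\alpha\in(0,\frac13)\setminus\mathcal B$. For each $\mu$, exactly one $\nu$ gives rotation number $\alpha$ [LR3, Theorem 3.2]. This $\nu$ depends continuously on $\mu$. So does $\beta$, because the invariant measure is unique and has no atoms.

At $\mu=0$ we have $\beta=\frac12$. The curve also meets the line $a=0$ [LR1, Theorem 2.1]. There $T^2(0,-1)=(0,1)$, so $\beta=2\alpha\ne\frac12$. Thus $\beta$ fills an interval, and almost every value in it violates (2). Herman's dichotomy gives dense orbits. ∎

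## 5. Necessity in Theorem 1

We construct non-linearizable piecewise Möbius maps. By (4), this shows that 2 implies 1. Take $\Lambda=0$.

### The model family

For $(s,z)\in[1,2]\times(0,1)$, let $r$ be the periodic function that is affine on $[0,z]$ and on $[z,1]$, with $r(0)=1/s$ and $r(z)=s$. Put $\varphi(x)=\int_0^xr^{-2}$. This is a $C^1$ piecewise Möbius diffeomorphism fixing $0$, $z$ and $1$.

There is a unique $t$ for which $f=\varphi+t$ has rotation number $\alpha$, and it depends continuously on $(s,z)$ [H2, Ch. III]. We have $\frac14\le f'\le4$ and $V\le8\log2$, so the constants in Section 3 are now absolute.

For $s=1$ the map is a rotation. For $s>1$ it is a two-break map with $c=0$, $c'=z$ and
$$\sigma_f(\{z\})=\frac{2(1-s^{-2})}{z(1-z)},\qquad\sigma_f(\{0\})=-s^2\sigma_f(\{z\}).$$
The involution $x\mapsto z-\varphi(x)$ is $4$-Lipschitz, conjugates $f$ to $f^{-1}$, and exchanges the breaks. Hence $m_n(0)\asymp m_n(z)$, and
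$$k_n:=\sigma_f(\{z\})\,m_n(z)\asymp\kappa_n .$$

The function $\beta(s,z)=\omega([0,z])$ is continuous, and $\beta(1,z)=z$. It tends to $0$ as $z\to0$ and to $1$ as $z\to1$, uniformly in $s$. Indeed, an arc of given $\omega$-measure covers $\mathbb T$ under boundedly many iterates, so its length is bounded below.

Suppose $\alpha\notin\mathcal B$. For $s>1$ close to $1$, the function $\beta(s,\cdot)$ is nonconstant on $[\frac13,\frac23]$. So it takes a value violating (2). By Proposition 9 we get non-linearizable maps with arbitrarily small $\operatorname{Var}f''$.

It remains to treat $\alpha\in\mathcal B\setminus\mathcal A$.

### Forcing growth

**Lemma 10.** *There are absolute constants $\xi_0,\delta_0\in(0,1)$ and $C_0$ with the following property. For $n\ge1$ and $0<\xi\le\xi_0$ there is a set $B\subset\mathbb T$, equal to $\mathbb T$ or to a closed arc of length $4\rho_n$, such that every model map with $k_n=\xi$ and $q_{n+1}\beta\in B$ satisfies*
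$$k_{n+1}\ge\xi(\rho_n+\delta_0\xi)(1-C_0\sqrt\xi).$$

*Proof.* We have $k_{n+1}=\xi\,w_n(z)$ and $\eta\asymp\sqrt\xi$. If $\rho>\sqrt\xi$, the claim follows from Proposition 7(a) with $B=\mathbb T$.

Suppose $\rho\le\sqrt\xi$. Below, $o(1)$ tends to $0$ with $\xi$, uniformly in all other data. Put
$$L=\min\Big(\frac9\xi,\frac1{100\rho}\Big),\qquad B=(-1)^{n+1}\,[L\rho,(L+4)\rho].$$
Note that $L\to\infty$ as $\xi\to0$.

First let $n$ be odd. By (13), $\vartheta=(L+O(1))\rho$ and $y$ is interior to $K$. So $d>0$, and (11) reads $u=u(0)+\xi\phi_d+O(\eta W)$.

Each cell of level $n+1$ has $\omega$-measure $\alpha_{n+1}$, and the integral of $1/m_{n+1}$ over it is $1+O(\eta)$. Counting these cells in $K$ and in $[c,y]$ gives
$$\int_0^1\frac{dt}u=\frac{1+O(\eta)}\rho,\qquad\int_0^d\frac{dt}u=(1+o(1))L.\tag{14}$$
The incomplete cell contributes $O(1)$, which is absorbed because $\rho=O(\eta)$ and $L\to\infty$.

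Put $H=\xi d(1-d)/8$, the oscillation of $\xi\phi_d$. We have $\max u=(1+o(1))W$ and $0<\min u\le(1+o(1))\rho$. Hence
$$(1-o(1))\max(\rho,H)\le W\le(1+o(1))(\rho+H).$$
On $[0,d]$, the function $\xi\phi_d$ is within $dH$ of its maximum. So $u\ge(1-d-o(1))W$ there. Now (14) gives
$$(1-d-o(1))\,L\max(\rho,H)\le d\le(1+o(1))\,L(\rho+H).$$

The right inequality gives $d\le\frac1{100}+\frac98d(1-d)+o(1)$, which forces $d\le\frac14$. If $L=1/(100\rho)$, the left inequality gives $d\ge\frac1{200}$. If $L=9/\xi$, dividing it by $d$ gives $(1-d)^2\le\frac89+o(1)$. In both cases
$$\tfrac1{200}\le d\le\tfrac14 .$$

By (10), $\int\phi_d\le-\delta_0$ for an absolute $\delta_0>0$. By (14) and the Cauchy–Schwarz inequality, $\int u\ge\rho(1-C\eta)$. Since $\phi_d(d)=0$ and $W\le C(\rho+\xi)$,
$$u(d)=\int_0^1u-\xi\int_0^1\phi_d+O(\eta W)\ge(\rho+\delta_0\xi)(1-C\eta).$$
Finally $w_n(z)=u(d)(1+O(\eta))$ by (9). This proves the claim for odd $n$.

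For even $n$, (13) shows that $y$ is interior to $K$ and that $q_{n+1}\omega(K)-\vartheta=(L+O(1))\rho$. Since $-\phi_d(1-t)=\phi_{1-d}(t)$, the same proof applies to $u(1-t)$ and $1-d$. ∎

### End of the proof

Let $\alpha\in\mathcal B\setminus\mathcal A$, and let $(x_n)$ be a solution of (1) with $x_n/\alpha_n\to\infty$.

*A comparison sequence.* Let $\xi_*>0$ be a small absolute constant. Choose $m$ so large that $x_m\le\delta_0\xi_*/2$ and $q_{m+1}>3$. Define
$$\xi_m=\xi_*,\qquad\xi_{n+1}=\xi_n(\rho_n+\delta_0\xi_n)(1-C_0\sqrt{\xi_n}).$$
By (3), if $\xi_*$ is small then $0<\xi_n\le\xi_0$ and $P_n=\prod_{j=m}^{n-1}(1-C_0\sqrt{\xi_j})\ge\frac12$.

The sequence $y_n=\delta_0\xi_n/(2P_n)$ satisfies $y_m\ge x_m$ and $y_{n+1}\ge y_n(\rho_n+y_n)$. Hence $y_n\ge x_n$, and
$$\xi_n/\alpha_n\to\infty.\tag{15}$$

*Choice of $\beta$.* Let $B_n$ be the set given by Lemma 10 for $n$ and $\xi_n$. A closed interval of length at least $2/q_{n+1}$ contains a closed interval of length at least $2/q_{n+2}$ on which $q_{n+1}\beta\in B_n$. This holds because
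$$4\rho_n/q_{n+1}\ge4\alpha_{n+1}\ge2/q_{n+2}.$$
Nested intervals give $\beta_*\in[1/q_{m+1},3/q_{m+1}]$ with $q_{n+1}\beta_*\in B_n$ for all $n\ge m$.

*A continuum of maps.* The level set $\{\beta=\beta_*\}$ is compact and separates the two ends of $[1,2]\times(0,1)$. It therefore contains a compact connected set $Z$ meeting both $s=1$ and $s=2$.

At $s=1$, all $k_n$ vanish. At a point of $Z$ with $s=2$ we have $\omega([0,z])\le6\alpha_m$, so $z\le Cm_m(z)$. There $k_m\ge m_m(z)/z\ge1/C$, which is at least $\xi_*$ if $\xi_*$ was chosen small.

If $k_n\ge\xi_n$ somewhere on $Z$, then by connectedness $k_n=\xi_n$ somewhere on $Z$. At that point $k_{n+1}\ge\xi_{n+1}$ by Lemma 10. By induction, $\max_Zk_n\ge\xi_n$ for all $n\ge m$.

Put $K_n=M_n/\alpha_n\ge1$. Since $|\sigma_f|(\mathbb T)$ is bounded on $Z$, (15) gives
$$\max_ZK_n\to\infty.\tag{16}$$

*Compactness.* For all large $n$, uniformly on $Z$, Proposition 7(a) gives
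$$K_{n+1}\le K_n+\varepsilon_nK_n^2,\qquad\varepsilon_n=C_Z(\theta^n+\alpha_n/\rho_n).$$
Hence $1/K_{n+1}\ge1/K_n-\varepsilon_n$. Also $\sum\varepsilon_n<\infty$, because $\alpha\in\mathcal B$.

At a linearizable point of $Z$ the sequence $K_n$ is bounded. So $1/K_n>2\sum_{j\ge n}\varepsilon_j$ for some large $n$. This inequality persists in a neighbourhood, where it gives $K_j\le2K_n$ for all $j\ge n$.

If every map in $Z$ were linearizable, compactness would contradict (16). This completes the proof of Theorem 1. ∎

## 6. Ergodicity and parameter lines

### An ergodicity criterion

We use essential values; compare the construction of type $\mathrm{III}_1$ diffeomorphisms in [HS].

**Proposition 11.** *Let $f$ be a two-break map with irrational rotation number. If $\max w_n\ge2\min w_n$ for infinitely many $n$, then the skew product (5) is ergodic.*

*Proof.* The map $f$ is ergodic for Lebesgue measure, by the theorem of Katok and Herman [H2, Ch. VII]. We use three facts from [S, §§3, 5].

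- The essential values of the cocycle $\log Df^j$ form a closed subgroup of $\mathbb R$.
- The skew product is ergodic if this subgroup is $\mathbb R$.
- A compact set $Y$ contains an essential value if, for each $A$ of positive measure, some set $A\cap f^{-j}A\cap\{\log Df^j\in Y\}$ has positive measure.

It suffices to find arbitrarily small nonzero essential values. Let $n\to\infty$ along the given sequence. The estimate $W/2\le\operatorname{osc}w_n\le C(\eta W+\kappa)$ shows that $W\to0$.

Fix a small $\tau>0$. Put $j=\lfloor\tau/W\rfloor$ and $h=g_{n+1}^j$. By Proposition 7(b), $|\log Dg_{n+1}^i|\le C\tau$ for $0\le i\le j$. Therefore
$$|h(x)-x|=j\,m_{n+1}(x)(1+O(\tau)).$$

On every cell $K$ of level $n$, the function $m_{n+1}/|K|$ takes a value at least $(1-o(1))W$ and a value at most $(\frac12+o(1))W$. So $\int_K|h'-1|\ge\tau|K|/4$, while $|h'-1|\le C\tau$. It follows that $\log h'$ lies in
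$$Y=\{s:\tau/10\le|s|\le C\tau\}$$
on a fixed proportion of every cell.

Let $A$ have positive measure. The cells shrink uniformly, so approximating $A$ by finite unions of intervals gives
$$\liminf|A\cap\{\log h'\in Y\}|>0.$$
Also $h\to\mathrm{id}$ uniformly with $\log h'$ bounded, so $|A\,\triangle\,h^{-1}A|\to0$. Thus $Y$ contains an essential value. Since $\tau$ is arbitrarily small, the proof is complete. ∎

### Proof of Theorem 3

Parametrize $\mathcal L$ by $t=-\nu$ on a line, and by $t=-\mu$ on the half-line. The lifts $f_t(x)$ are $C^1$ in $(t,x)$. Differentiating the recurrence gives, at the ray of $v=(x_1,x_0)$,
$$2\pi\,\partial_tf_t^k=|T^kv|^{-2}\sum_{j=1}^k\chi(x_j).\tag{17}$$
Here $\chi(x)=x^2$ on a line and $\chi(x)=x|x|$ on the half-line.

On a line, (17) is positive for $k\ge2$. On the half-line we have $x_{j-1}+x_{j+1}=\mu|x_j|$. Hence $\chi(x_{j-1})+\chi(x_{j+1})\ge0$, with equality only if $x_j=0$.

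In both cases $F_t=f_t^4$ satisfies $\partial_tF_t>0$. So the rotation number $\alpha(t)$ is continuous and nondecreasing. Continuity shows that $\Sigma$ has no isolated points. Only countably many points of $\Sigma$ have rational rotation number.

**(a)** Call a rational $p/q$ in the interior of the range of $\alpha(\cdot)$ *degenerate* if it is attained at a single parameter $t_0$. Taking limits from both sides gives $f_{t_0}^q=\mathrm{id}+p$. The atoms in (7) must then cancel, so $f_{t_0}^i(c_+)=c_-$ for some $i$.

Let $p/q$ be degenerate, and let $P/Q$ run through the fractions with $Pq-pQ=1$ and $Q\to\infty$. We claim that only finitely many of them are degenerate.

Suppose $P/Q$ is degenerate, with parameter $t>t_0$ close to $t_0$. Then $c_+$ and $c_-$ lie on one periodic orbit of $f_t$. The map $G=f_t^q-p$ has rotation number $1/Q$, so it sends each point of this orbit to its right neighbour.

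At $t_0$ we have $4\,\partial_tf_t^q=\partial_tF_t^q>0$. Hence $G-\mathrm{id}\ge\delta(t-t_0)$, with $\delta>0$ independent of $t$. On the other hand, $f_t^i(c_+)$ is within $O(t-t_0)$ of $c_-$. So $c_-=G^jf_t^i(c_+)$ with $|j|$ bounded independently of $t$.

It remains to note that for fixed $n\ne0$ the equation $f_t^n(c_+)=c_-$ has finitely many solutions. It forces $x_{|n|}=0$ for a solution with $x_0=0$ and $x_1=\pm1$. For each of the finitely many sign patterns, $x_{|n|}$ is a polynomial in $t$ of degree exactly $|n|-1$. This proves the claim.

So the nondegenerate rationals are dense in the range of $\alpha(\cdot)$. Every neighbourhood of a point of $\Sigma$ therefore contains whole nontrivial intervals $\{\alpha(t)=p/q\}$, with $q$ arbitrarily large. This proves (a).

**(b)** We use Herman's argument [H1]. Let $I$ be a compact interval whose interior meets $\Sigma$. Let $E_K$ be the set of $t\in\Sigma\cap I$ for which a $K$-Lipschitz homeomorphism conjugates $f_t$ to a rotation. For $t\in E_K$ and $t'\in I$,
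$$|\alpha(t')-\alpha(t)|\le K\|f_{t'}-f_t\|_\infty\le C_IK|t'-t|.$$
If $\Sigma\cap I$ were null, then $\bigcup_{K\in\mathbb N}\alpha(E_K)$ would be null. By Theorem 1, this union contains almost every point of the nontrivial interval $\alpha(I)$, a contradiction.

**(c)** The following estimate is in the spirit of Tsujii [Ts]. We work in a compact parameter interval, on which all constants may depend.

Let $t_0<t_1$, and write $F_0,F_1$ for the corresponding maps. Suppose $F_0$ has rotation number greater than $p/q$. Suppose $F_1$ has irrational rotation number $p/q+\delta$, with $p/q$ a convergent of index at least $2$. We claim that
$$t_1-t_0\le C\delta.\tag{18}$$

Put $G=F_1^q-p$ and $m=G-\mathrm{id}$. Since $F_0^q>\mathrm{id}+p$,
$$m(x)\ge F_1^q(x)-F_0^q(x)=\sum_{j=1}^q|F_1^{q-j}(I_j)|,\qquad I_j=[F_0^jx,\ F_1F_0^{j-1}x].$$
Each $I_j$ has length at least $(t_1-t_0)/C$. Its image under $F_1^{q-j}$ lies in $[x+p,G(x)+p]$, so $I_j\subset[G^{-1}F_1^jx,F_1^jx]$. By (D3), $DF_1^{q-j}\asymp m(x)/m(F_1^jx)$ on $I_j$. Hence
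$$(t_1-t_0)\sum_{j=1}^q\frac1{m(F_1^jx)}\le C.$$
Integrate against the invariant measure of $F_1$. Since $\int m^{-1}\ge(\int m)^{-1}=1/(q\delta)$, we obtain (18). The same estimate holds to the left of $p/q$.

Fix $2<\tau<3$. If $\alpha(t)$ is irrational and $t\notin\Omega_R$, then $4\alpha(t)$ has irrationality exponent at least $3$, by Theorem 1. So infinitely many of its convergents satisfy $|4\alpha(t)-p/q|<q^{-\tau}$.

By (18), the parameters corresponding to a given $p/q$ lie in two intervals of length $O(q^{-\tau})$. There are $O(q)$ numerators for each $q$. The set of parameters lying in infinitely many of these intervals has dimension at most $2/\tau$. Let $\tau\to3$.

**(d)** Let $t_+$ be the right endpoint of a nontrivial bounded interval $\{\alpha(t)=p/q\}$ as in (a). Then $f_{t_+}^q-p-\mathrm{id}$ is nonnegative and has a zero. It is not identically zero, since otherwise $\partial_tF_t>0$ would make $p/q$ degenerate.

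Let $t\downarrow t_+$ through parameters with irrational rotation number. Eventually $p/q$ is a convergent $p_{n+1}/q_{n+1}$ of $\alpha(t)$. Then $\min m_{n+1}\to0$, while $\max m_{n+1}$ has a positive limit. The function $m_n$ stays between positive constants, because $f_{t_+}$ has no periodic point of period less than $q$. Thus $\max w_n\ge2\min w_n$ for all such $t$ in some interval $(t_+,t_++\varepsilon)$.

Let $U_Q$ be the union of these intervals over all $q\ge Q$. Each $t_+$ is a limit from the right of points of $\Sigma$. So by the proof of (a), $U_Q\cap\Sigma$ is open and dense in $\Sigma$. The parameters in $\Sigma\cap\bigcap_QU_Q$ with irrational rotation number form a residual subset of $\Sigma$, and Proposition 11 applies to each of them. ∎

## 7. Density of periodic maps

**Lemma 12.** *Suppose that $a>b$, that $f^n(c_+)=c_-$ for some $n>0$, and that the rotation number is a rational $p/q\in(0,\frac12)$. Then $T=T_{ab}$ has finite order.*

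The direction of the connection matters. The statement fails with $c_+$ and $c_-$ exchanged [LR2, Example 4.3].

*Proof.* Take $n$ minimal and put $v_j=T^j(0,1)$. The rays of $v_0,\dots,v_n$ are distinct, and hence so are those of $v_1,\dots,v_{n+1}$. By reversibility, $v_n$ is exactly $(0,-1)$ [LR1, Theorem 3.4].

Work on the universal cover of $\mathbb R^2\setminus\{0\}$. Let $E$ be the space of functions $L$ that are linear between consecutive lifts of the rays of $v_1,\dots,v_n$ and obey the following rule. On crossing the ray of $v_j$ counterclockwise, the linear form $L$ changes by
$$(a-b)\,L(v_j)\det(v_j,\cdot\,).\tag{19}$$
The space $E$ is two-dimensional and is invariant under the deck transformation $\Delta$.

It is also invariant under $L\mapsto L\circ T$. On crossing the ray of $v_0$ counterclockwise, the matrix of $T$ changes by $-(a-b)\det(v_0,\cdot\,)\,v_1$. This cancels the jump of $L$ at $v_1$. On crossing the ray of $v_n$, the matrix changes by $(a-b)\det(v_n,\cdot\,)\,v_{n+1}$. This creates the jump (19) at $v_n$. Elsewhere $T$ is locally linear and carries the rule at $v_{j+1}$ to the rule at $v_j$.

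Since $a>b$, each $L\in E$ is locally convex where it is positive, and locally concave where it is negative. On a sector of angle less than $\pi$, a convex function vanishing on both boundary rays is nonpositive. Therefore **the zero rays of a nonzero $L\in E$ are at least $\pi$ apart.**

The map $G=\Delta^{-p}T^q$ fixes a ray. The elements of $E$ vanishing on this ray form a $G$-invariant line $\mathbb RL_0$.

Suppose $G$ does not act on $E$ as a scalar. Then this line is a full eigenspace, so it is preserved by $T$ and $\Delta$, which commute with $G$. Thus $L_0$ vanishes on a whole periodic orbit of rays. That orbit has $q\ge3$ rays per turn, a contradiction.

So $G$ acts on $E$ as a scalar. On a small sector on either side of a fixed ray, $E$ restricts to the space of all linear forms. Hence $G$ is a positive scalar there, and by area preservation it is the identity. The set of fixed rays is therefore open and closed, and $G=\mathrm{id}$. ∎

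**Lemma 13.** *Fix $n>0$ and an irrational $\alpha$. At most countably many $(a,b)$ have rotation number $\alpha$ and satisfy $f^n(c_+)=c_-$.*

*Proof.* Necessarily $n\ge2$. By [LR2, Theorem 3.4], each such map has an invariant circle that meets every ray once and consists of finitely many arcs of level sets of quadratic forms.

Rescale this circle and parametrize it by $\gamma:\mathbb T\to\mathbb R^2$, with $\det(\gamma,\gamma')=1$ and $\gamma(0)$ on the ray $c_+$. Area preservation gives $T\gamma(s)=\gamma(s+\alpha)$.

We have $\gamma''=-Q\gamma$, where the measure $Q$ is a piecewise continuous density plus finitely many atoms. The map $T$ is locally linear along $\gamma$ except at $s=0$ and $s=n\alpha$. So $Q(\cdot+\alpha)=Q$ away from these two points. Since $\alpha$ is irrational, there are constants $\lambda,\kappa$ with
$$\gamma''+\Big(\lambda+\kappa\sum_{j=1}^n\delta_{j\alpha}\Big)\gamma=0.\tag{20}$$
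The first coordinate $x(s)$ of $\gamma$ vanishes exactly at $0$ and $n\alpha$. Its sign at every point depends only on $\alpha$ and $n$.

*The number $\lambda$ determines $(a,b)$.* Take two parameters with the same $\lambda$, with data $x,\kappa$ and $\tilde x,\tilde\kappa$. Integrating $x\tilde x''-\tilde xx''$ over $\mathbb T$ gives
$$(\kappa-\tilde\kappa)\sum_{j=1}^nx(j\alpha)\,\tilde x(j\alpha)=0.$$
The sum is positive, so $\kappa=\tilde\kappa$. Then $x$ and $\tilde x$ solve the same equation and vanish at $0$, so they are proportional. Finally, $a$ and $b$ are the values of $(x(s+\alpha)+x(s-\alpha))/x(s)$ where $x>0$ and where $x<0$.

*Only countably many $\lambda$ occur.* Fix $s_0\notin\mathbb Z\alpha+\mathbb Z$. Near $\gamma(s_0)$, the map $T^{q_i}$ is a matrix product with a fixed itinerary. Its trace is a fixed polynomial $P_i(a,b)$.

For large $i$, this matrix translates the parameter by $\pm\alpha_i$ within an arc on which $\gamma''=-\lambda\gamma$. Hence
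$$P_i(a,b)=2\cos(\alpha_i\sqrt\lambda).$$

All our parameters lie on the algebraic curve $x_n(a,b)=0$ given by the connection and its fixed itinerary. So there is a nonzero polynomial $\Phi$ with $\Phi(P_i,P_{i+1})=0$ at all of them. Thus $\sqrt\lambda$ is a zero of the entire function
$$\zeta\mapsto\Phi(2\cos\alpha_i\zeta,\ 2\cos\alpha_{i+1}\zeta).$$
Since $\alpha_i/\alpha_{i+1}$ is irrational, the arguments are dense in $[-2,2]^2$ for real $\zeta$. The function is therefore not identically zero, and it has only countably many zeros. ∎

**Proof of Theorem 4.** The set $\Omega_{SB}$ is closed [LR3, Theorem 2.1], so it suffices to approximate each of its points by periodic parameters. On the diagonal $a=b$ this is clear. By the symmetry exchanging $a$ and $b$, we may assume $a>b$.

Fix $\mu$ at its given value. Arbitrarily close to the given point there is a $\nu$-interval on which the rotation number is nonconstant and lies in $(0,\frac12)$. For large $n$, the lift $f^n(c_+)$ varies by more than $2$ over this interval. So $f^n(c_+)=c_-$ at an interior point. By (17) and the implicit function theorem, this equation holds on a short arc of parameters through that point.

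By Lemma 13, the rotation number cannot be a constant irrational on this arc. Being continuous, it takes a rational value there. By Lemma 12, the corresponding map has finite order. ∎
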